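\documentclass[oneside,11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb,enumerate,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{klem}[thm]{Key Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Hb}{\mathrm H_{\mathrm b}}
\newcommand{\Hr}{\widetilde{\mathrm H}}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fj}{\mathfrak j}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Lk}{Lk}
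\DeclareMathOperator{\res}{res}

\begin{document}

\title[Stability over arbitrary commutative rings]{Stability in bounded cohomology for symplectic groups over arbitrary commutative rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every commutative ring $A$ the bounded cohomology of $\Sp_{2r}(A)$ in degree $q$ is independent of $r$ once $r\ge 4q+8$. No hypothesis on the dimension or the stable rank of $A$ is needed, although ordinary cohomology is unstable in this generality. The same range applies to principal congruence subgroups of any level and, if $A$ is finitely generated, to arbitrary subgroups of finite index. Gromov's mapping theorem reduces the problem to polynomial rings over $\Z$. For these we show, by a patching argument, that congruence versions of the symplectic Stiefel complexes are uniformly acyclic in a range independent of the number of variables.
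\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Statement of results}
Bounded cohomology $\Hb^\bullet$, with trivial real coefficients, is \emph{stable} along a sequence of groups $(\Gamma_r)$ if in each degree $q$ the spaces $\Hb^q(\Gamma_r)$ are isomorphic from some index $r_0(q)$ on. De la Cruz Mengual and Hartnick \cite[Thm.~1.1]{DH} proved stability along sequences of lattices in $\Sp_{2r}(\R)$ or in $\Sp_{2r}(\C)$, with a range $r_0(q)$ exponential in $q$. In degrees $q<2r$ the bounded cohomology of such a lattice is the continuous bounded cohomology of the ambient Lie group \cite[Cor.~1.4]{MonodSS}. Their theorem therefore amounts to stability along $(\Sp_{2r}(A))$ for the two rings $A=\Z$ and $A=\Z[i]$.

We extend it to all commutative rings and all levels, with a single linear range. All groups are discrete, and $\Sp_{2r}(A,\fa)$ denotes the kernel of $\Sp_{2r}(A)\to\Sp_{2r}(A/\fa)$.

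\begin{thm}\label{main}
Let $A$ be any commutative ring and $\fa\subset A$ any ideal. The restriction map
\[
\Hb^q(\Sp_{2r+2}(A,\fa))\longrightarrow \Hb^q(\Sp_{2r}(A,\fa))
\]
is injective for $r\ge 4q+4$ and bijective for $r\ge 4q+8$. In particular, $\Hb^\bullet$ is stable along $(\Sp_{2r}(A))_{r\ge1}$, in a range that does not depend on $A$.
\end{thm}

The freedom to choose a lattice in each rank also has a counterpart.

\begin{thm}\label{finiteindex}
Let $A$ be a finitely generated commutative ring, and for each $r$ let $\Gamma_r<\Sp_{2r}(A)$ be any subgroup of finite index. Then $\Hb^q(\Sp_{2r}(A))\to\Hb^q(\Gamma_r)$ is bijective for $r\ge4q+8$. Hence $\Hb^\bullet$ is stable along $(\Gamma_r)_{r\ge1}$ with range $4q+8$.
\end{thm}

This applies, for instance, to the symplectic universal lattices $\Sp_{2r}(\Z[x_1,\dots,x_d])$, for any number $d$ of variables.

Stability in bounded cohomology goes back to Monod's work on $\SL_n$ \cite{MonodStab}. The method of \cite{DH} was extended to other classical Lie groups in \cite{DHQ,DHS}. The closest result to ours is due to Kastenholz and Sroka \cite{KS}. They prove stability along $(\Sp_{2r}(A))$ with range $2q+3$ when $A$ is $\Z$ or a field of characteristic zero; for these rings their range is better than ours. They also treat general linear groups over rings of finite stable rank, and they expect a symplectic analogue conditional on the unitary stable rank, as in ordinary homology \cite{MvdK,SW}. Theorem~\ref{main} shows that for commutative rings no such condition is needed. This is a special feature of bounded cohomology.

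\begin{rem}[Ordinary cohomology]
Let $A$ be the ring of continuous complex functions on $\bigsqcup_{k\ge1}S^{4k-1}$. Taking homotopy classes gives a non-zero homomorphism
\[
\Sp_{2r}(A)\to\pi_{4r-1}(\Sp_{2r}(\C))\otimes\R\cong\R .
\]
It vanishes on $\Sp_{2r-2}(A)$, because $\pi_{4r-1}(\Sp_{2r-2}(\C))$ is finite. So for this ring the restriction map on $\mathrm H^1(-;\R)$ is never injective.
\end{rem}

\subsection{Polynomial resolutions and congruence Stiefel complexes}
Over a general ring, complexes of unimodular vectors need not even be connected, so Quillen's stability method does not apply directly. Our proof has two parts.

First we replace $A$ by a simplicial ring made of polynomial rings, as in the Gersten--Swan construction of higher K-theory. The resulting simplicial groups may have complicated higher homotopy groups, but by Gromov's mapping theorem bounded cohomology does not see them. This reduces both theorems to the rings $\Z[x_1,\dots,x_d]$, provided the range is independent of $d$.

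For polynomial rings we use a version of the symplectic Stiefel complexes of \cite{DH}. It consists of isotropic frames congruent to a standard frame, in the spirit of Charney's complexes for congruence subgroups \cite{Charney}. We contract a cycle in this complex one variable at a time. The model is the Quillen--Suslin solution of Serre's problem \cite{Lam}, from which we borrow monic polynomials and patching. The new ingredient is a moving lemma that lets us patch cycles of any degree. The number of moves depends on $d$, but the rank needed for a move does not.

\subsection{Outlook and future work}
We do not determine the optimal range in Theorem~\ref{main}. It cannot be smaller than $q/2$, so ours is optimal up to a constant factor. Indeed, the Euler class of the discrete group $\SL_{2r}(\R)$ is bounded \cite{Gromov} and is non-zero on $\SL_2(\R)^r<\Sp_{2r}(\R)$ \cite{Milnor}. By antisymmetrizing, we can represent it by a bounded class that changes sign under conjugation by a reflection. This class vanishes on $\Sp_{2r-2}(\R)$, which commutes with a reflection. It would be interesting to find the best slope valid for all rings, and to treat the other Chevalley groups.

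\subsection{Structure of the article}
Section~\ref{sec:red} states the reduction to polynomial rings and the result in the polynomial case, and deduces the main theorems. Section~\ref{sec:stiefel} introduces the complexes and proves the moving lemma. Section~\ref{sec:gp} supplies general position, and Section~\ref{sec:acyc} establishes uniform acyclicity. The statements of Section~\ref{sec:red} are proved in Section~\ref{sec:ss}. Appendix~\ref{app:facts} lists the published results (B1)--(B4) and (K1)--(K5) that we use. Appendix~\ref{app:col} defines \emph{colored} and \emph{half-acyclic} complexes and proves two lemmas about them.

\medskip
{\bf Notational conventions.} Rings are commutative, and have a unit unless we call them non-unital. We write $P=\Z[x_1,\dots,x_d]$ and $P^+=(x_1,\dots,x_d)$. The module $R^{2r}$ carries the form $\omega$ with symplectic basis $e_1,\dots,e_r,f_1,\dots,f_r$, and $\tau_u(c)$ is the transvection $v\mapsto v+c\,\omega(v,u)u$. We put $G_r(R)=\Sp_{2r}(R)$. For a non-unital ring $\fa$, let $G_r(\fa)$ be the group of symplectic matrices $1+x$ where $x$ has entries in $\fa$. If $\fa$ is an ideal of $A$, this is $\Sp_{2r}(A,\fa)$.

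The root elements $x_\alpha(c)$ generate the elementary subgroup $E_r(R)$, and $E_r(R,\fa)$ is the normal closure in $E_r(R)$ of those with $c\in\fa$. For $S\subset\{1,\dots,r\}$, the stabilizer of $e_S=(e_i)_{i\in S}$ is $U_S\rtimes L_S$. Here $U_S$ is a nilpotent product of root subgroups, and $L_S\cong G_{r-|S|}$ fixes $e_i$ and $f_i$ for all $i\in S$. We embed $G_{r-1}$ in $G_r$ as $L_{\{1\}}$. Homology has real coefficients, and $|\sigma|$ is the number of vertices of a simplex $\sigma$.

\section{The reduction to polynomial rings}\label{sec:red}

\subsection{A criterion for stability over all rings}

\begin{defn}
A homomorphism $H\to G$ is an \emph{$\ell$-equivalence} if $\Hb^j(G)\to\Hb^j(H)$ is bijective for $j<\ell$ and injective for $j=\ell$. Equivalently, the mapping cone $\ell^\infty(G^\bullet)\oplus\ell^\infty(H^{\bullet-1})$ of the map of inhomogeneous bounded cochains is exact in degrees $\le\ell$.
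\end{defn}

\begin{klem}\label{key}
Let $\ell\ge0$ and $r_0\ge3$. Assume that for all $d\ge0$ and $r\ge r_0$ the following maps are $\ell$-equivalences:
\begin{enumerate}
\item[\rm(P1)] the inclusion $G_r(P^+)\to G_{r+1}(P^+)$;
\item[\rm(P2)] the inclusion of any finite-index subgroup into $G_r(P)$.
\end{enumerate}
Then for all $r\ge r_0$ the following maps are $\ell$-equivalences as well:
\begin{enumerate}
\item[\rm(i)] the inclusion $G_r(\fa)\to G_{r+1}(\fa)$, for every non-unital ring $\fa$;
\item[\rm(ii)] the inclusion of any finite-index subgroup into $G_r(A)$, for every finitely generated ring $A$.
\end{enumerate}
\end{klem}

\subsection{Summary of results in the polynomial case}
Most of the article is occupied by the verification of these hypotheses.

\begin{thm}\label{poly}
For every $\ell\ge0$, conditions {\rm(P1)} and {\rm(P2)} hold with $r_0=4\ell+4$.
\end{thm}

Theorems~\ref{main} and~\ref{finiteindex} follow from Key Lemma~\ref{key} and Theorem~\ref{poly} by taking $\ell=q$ and $\ell=q+1$.

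\section{The congruence Stiefel complexes}\label{sec:stiefel}

\subsection{Definition and transitivity}
A tuple of vectors in $R^{2r}$ is \emph{unimodular} if it is a basis of a direct summand, that is, if its maximal minors generate $R$.

\begin{defn}
Let $I\subset R$ be an ideal and $m\le r$. The \emph{congruence Stiefel complex} $X^m_r(R,I)$ is the following complex with colors $1,\dots,m$. A vertex of color $i$ is a unimodular vector $v\equiv e_i \pmod I$. Vertices of distinct colors span a simplex if they are pairwise orthogonal and form a unimodular tuple. We call $(e_1,\dots,e_m)$ the \emph{standard simplex}.
\end{defn}

The group $G_r(I)$ acts on this complex, preserving colors, and the complex is functorial in the pair $(R,I)$.

Fix $\fb\in\{P,P^+\}$. For $n\ge2$, let $I_n$ be the intersection of $\fb$ with all ideals of $P$ of index at most $n$. There are finitely many such ideals, so $\fb/I_n$ is finite. We shall use two properties of $I_n$.
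\begin{itemize}
\item A maximal ideal of $P$ that does not contain $I_n$ has index greater than $n$.
\item A homomorphism of polynomial rings that sends the variables to polynomials without constant term respects the ideals $I_n$. This holds because taking preimages does not increase the index.
\end{itemize}

\begin{lem}\label{trans}
The group $G_r(I_n)$ is transitive on the simplices of $X^m_r(P,I_n)$ with a given set $S$ of colors.
\end{lem}

\begin{proof}
A simplex $\sigma$ is half of a symplectic basis of a non-degenerate summand. The orthogonal complement of this summand is free by (K1). It therefore contains a unimodular vector unless it is zero, and by induction it has a symplectic basis. Thus $\sigma=ge_S$ with $g\in G_r(P)$, and $g$ fixes $e_S$ modulo $I_n$.

Modulo its nilradical, $P/I_n$ is a finite product of finite fields and possibly one copy of $\Z$. Hence $L_S(P/I_n)$ is generated by root elements, as is $U_S(P/I_n)$. So there is $g'\in G_r(P)$ with $g'e_S=e_S$ and $g'\equiv g\pmod{I_n}$. Then $gg'^{-1}\in G_r(I_n)$ maps $e_S$ to $\sigma$.
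\end{proof}

\subsection{The moving lemma}
From now on we assume $r\ge2m+2$. For $1\le i\le m+1$ put $a_i=f_i$ and $a_i'=f_i+f_{m+1+i}$. These $2m+2$ vectors are pairwise orthogonal and form part of a basis. Define
\[
\lambda,\lambda'\colon R^{2r}\to R^{m+1},\qquad \lambda(u)=(\omega(u,a_i))_i,\quad \lambda'(u)=(\omega(u,a_i'))_i .
\]
For a tuple $\sigma$ of at most $m$ vectors, let $\fd(\sigma)$ be the product of the ideal of maximal minors of $\lambda(\sigma)$ with that of $\lambda'(\sigma)$. Its formation commutes with change of rings. For faces of the standard simplex we have $\fd(\sigma)=R$.

\begin{lem}[Moving lemma]\label{move}
Let $K$ be an $m$-colored complex with half-acyclic links, and let $\varphi,\psi\colon K\to X^m_r(R,I)$ be color-preserving simplicial maps. Let $h\in G_r(R)$ and $s\in R$, and let $J\subset I$ be an ideal with $sJ=J$. Suppose that $\varphi(v)\equiv\psi(v)\pmod J$ for all vertices $v$, that $s\in\fd(h\varphi\sigma)$ for all simplices $\sigma$, and that one of the following holds:
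\begin{enumerate}
\item[\rm(a)] $s\in\fd(h\psi\sigma)$ for all simplices $\sigma$;
\item[\rm(b)] $\lambda h\varphi=\lambda h\psi$ or $\lambda' h\varphi=\lambda' h\psi$.
\end{enumerate}
Then $\varphi_*=\psi_*$ on $\Hr_k(K)$ whenever $2k+3\le m$.
\end{lem}

\begin{proof}
We only use that the $a_i,a_i'$ are pairwise orthogonal and part of a basis. Replacing them by their images under $h^{-1}$, we may assume $h=1$.

Consider pairs $(v,u)$, where $v$ is a vertex of $K$ and $u\in R^{2r}$ satisfies $u\equiv\varphi(v)\pmod J$. Declare pairs $(v_j,u_j)$ to span a simplex if the $v_j$ are distinct and span a simplex of $K$, and the $u_j$ are pairwise orthogonal. Let $Y$ and $Y'$ be the full subcomplexes defined by the conditions
\[
\lambda(u)=\lambda(\varphi v)\qquad\text{and}\qquad\lambda'(u)=\lambda'(\psi v),
\]
respectively. Both project to $K$. The map $\varphi$ gives a section of $Y\to K$, and $\psi$ gives a section of $Y'\to K$.

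\emph{Step 1: $(v,u)\mapsto u$ is a simplicial map $Y\to X^m_r(R,I)$.}
Let $(v_j,u_j)_j$ be a simplex over $\sigma$, and let $\fq$ be the ideal of maximal minors of $(u_j)_j$. By the Cauchy--Binet formula $\fq$ contains the maximal minors of $\lambda(\varphi\sigma)$. Hence it contains $s$, and so $J$. Since $\varphi\sigma$ is unimodular, we also have $\fq+J=R$. Thus $\fq=R$.

\emph{Step 2: $Y\to K$ and $Y\cap Y'\to K$ induce isomorphisms on $\Hr_k$.}
The preimage of a simplex $\sigma$ under either map is a flag complex. By Lemmas~\ref{fibre} and~\ref{ample}, it suffices to show that it is ample. Let $(v_j,u_j)$ be vertices of $Y$ over distinct vertices $v_j$ of $\sigma$, and let $v$ be another vertex of $\sigma$. We find a common neighbor over $v$ that lies in $Y\cap Y'$.

Since $(\lambda,\lambda')$ is split surjective, there is $u^0\equiv\varphi(v)\pmod J$ with $\lambda(u^0)=\lambda(\varphi v)$ and $\lambda'(u^0)=\lambda'(\psi v)$. For $c\in J^{m+1}$, the vector $u=u^0+\sum c_ia_i$ has the same three properties. It is orthogonal to all $u_j$ if and only if
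\[
\lambda(\varphi v_j)\cdot c=-\omega(u_j,u^0)\qquad\text{for all }j.
\]
The right-hand sides lie in $J=sJ$, because $\omega(\varphi v_j,\varphi v)=0$. The ideal of maximal minors of the matrix $M$ of this system contains $s$, so $MM'=s\cdot\mathrm{id}$ for some matrix $M'$. Hence the system has a solution in $J^{m+1}$.

\emph{Step 3.} In case (a), Steps 1 and 2 also apply to $Y'$, by symmetry. A class $z\in\Hr_k(K)$ lifts to a class $\tilde z\in\Hr_k(Y\cap Y')$. In $Y$ this lift agrees with the one given by $\varphi$, and in $Y'$ it agrees with the one given by $\psi$. So the image of $\tilde z$ in $X^m_r(R,I)$ equals both $\varphi_*z$ and $\psi_*z$. In case (b), we may assume by symmetry that $\lambda\varphi=\lambda\psi$. Then $\varphi$ and $\psi$ both give sections of $Y\to K$, and these agree on $\Hr_k$ by Step 2.
\end{proof}

\section{General position over polynomial rings}\label{sec:gp}

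We now produce elements $s$ to which the moving lemma applies. The residue fields of $P$ are finite, which obstructs general position when they are small. The role of $I_n$ is to make all simplices standard over the small residue fields.

\subsection{Two lemmas}

\begin{lem}\label{word}
There are $u_1,\dots,u_M\in\Z^{2r}$, each orthogonal to all $a_i$ or to all $a_i'$, such that
\[
\gamma(w)=\tau_{u_1}(w_1)\cdots\tau_{u_M}(w_M)
\]
has the following properties over every field $\kappa$. The map $\gamma\colon\kappa^M\to G_r(\kappa)$ is onto, and preimages under $\gamma$ of subvarieties of codimension $\ge2$ have codimension $\ge2$.
\end{lem}

\begin{proof}
Choose a symplectic basis $(e_i',f_i')$ of $\Z^{2r}$ in which all $a_i$ and $a_i'$ occur among the $f_j'$. Each of the vectors $e_i'$, $f_i'$ and $f_i'+f_j'$ has the required orthogonality property. Every root element for this basis is a product of boundedly many transvections along these vectors. Indeed, the $e_i'$ and $f_i'$ give the long root elements and the corresponding Weyl reflections. The short root elements are the conjugates of $\tau_{f_i'+f_j'}(c)\tau_{f_i'}(-c)\tau_{f_j'}(-c)$ by products of these reflections. By the Bruhat decomposition, a sufficiently long word $\gamma_0$ in such transvections is therefore surjective over every field.

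Put $\gamma(w,w')=\gamma_0(w)\gamma_0(w')$. The morphism $\gamma_0$ is flat on a dense open set $O$. So $\gamma$ is flat wherever $w\in O$ or $w'\in O$, and the remaining set has codimension $\ge2$.
\end{proof}

Let $D$ be $\Z$ or $\kappa[t]$, with $\kappa$ a finite field. Call an ideal $\fj\subset D[w_1,\dots,w_L]$ \emph{thin} if two conditions hold. First, its zero set over the fraction field of $D$ is empty or has codimension $\ge2$. Second, for every maximal ideal $\fp\subset D$ its zero set misses some point of $(D/\fp)^L$. For $L=0$, the only thin ideal is $D$.

\begin{lem}\label{thin}
Let $\fj$ be thin and $L\ge1$. There is a residue class modulo a non-zero ideal of $D$ such that, for all but finitely many $c$ in this class, the substitution $w_1=c$ turns $\fj$ into a thin ideal of $D[w_2,\dots,w_L]$.
\end{lem}

\begin{proof}
For all but finitely many $c$, the hyperplane $w_1=c$ contains no component of the zero set over the fraction field. Then the first condition is preserved.

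Choose generators of $\fj$, of degree at most $b$, and view them as polynomials in $w_2,\dots,w_L$. Since the zero set contains no hyperplane, the ideal of $D[w_1]$ generated by their coefficients contains a non-zero $\delta\in D$. If $\delta\notin\fp$, then for every $c$ some generator remains a non-zero polynomial modulo $\fp$ after the substitution. If moreover $|D/\fp|>b$, this polynomial takes a non-zero value. Finitely many $\fp$ are left. For each of them, prescribe $c$ modulo $\fp$ to be the first coordinate of a point outside the zero set.
\end{proof}

\subsection{The general position statement}

\begin{prop}\label{gp}
Let $\Sigma$ be a set of simplices of $X^m_r(P,I_n)$ with $2m|\Sigma|\le n$.
\begin{enumerate}
\item[\rm(i)] There are $h_0,\dots,h_{d+1}\in G_r(P)$ and elements $s_0,\dots,s_{d+1}$ generating the unit ideal of $P$ such that $s_i\in\fd(h_i\sigma)$ for all $i$ and all $\sigma\in\Sigma$.
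\end{enumerate}
Fix $N\ge1$, and call $g\in G_r(I_n)$ \emph{short} if $g=\prod_{i=0}^{d+1}h_i^{-1}\gamma(c_i)h_i$ with $c_i\in(s_i^NI_n)^{\oplus M}$.
\begin{enumerate}
\item[\rm(ii)] If $d=0$, there is a short $g$ with $\fd(g\sigma)=\Z$ for all $\sigma\in\Sigma$.
\item[\rm(iii)] If $d\ge1$, then after a change of variables preserving $P^+$ the following holds, with $B=\Z[x_1,\dots,x_{d-1}]$. There are short $g_0,\dots,g_d$ and elements $y_0,\dots,y_d\in B$ generating the unit ideal of $B$ such that $y_i\in\fd(g_i\sigma)$ for all $i$ and all $\sigma\in\Sigma$.
\end{enumerate}
\end{prop}

\begin{proof}
We use the following \emph{covering principle}. Suppose that a subset of a Noetherian ring of Krull dimension $b$ contains, for each finite set of maximal ideals, an element outside all of them. Then $b+1$ of its elements generate the unit ideal: choose each one outside the minimal primes over the ideal generated by its predecessors. Recall that $\dim P=d+1$ and $\dim B=d$.

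\emph{Step 1: residue fields.} Let $\fp$ be a prime of $P$ with residue field $\kappa$. For $\sigma\in\Sigma$, let $Z_\sigma$ be the variety over $\kappa$ of all $g\in G_r$ with $\fd(g\sigma)=0$. Such a $g$ maps some line in the span of $\sigma$ into $\ker\lambda$ or $\ker\lambda'$. For a fixed line this condition has codimension $m+1$, and the lines form a variety of dimension at most $m-1$. Hence $Z_\sigma$ has codimension $\ge2$.

If $\fp$ is maximal, then some $g\in G_r(\kappa)$ lies outside all $Z_\sigma$. For $\fp\supset I_n$ take $g=1$. Otherwise $|\kappa|>n$. For each $\sigma$, choose a maximal minor of $\lambda(\gamma(w)\sigma)$ and one of $\lambda'(\gamma(w)\sigma)$ that are non-zero in $\kappa[w]$. The product of all these minors has degree at most $2m|\Sigma|<|\kappa|$ in each variable, so it takes a non-zero value.

\emph{Step 2: proof of {\rm(i)}.} Given finitely many maximal ideals, Step 1, Lemma~\ref{word} and the Chinese remainder theorem give $h=\gamma(w)\in G_r(P)$ such that $\prod_\sigma\fd(h\sigma)$ lies in none of them. Now apply prime avoidance and the covering principle.

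\emph{Step 3: the family of short elements.} Let $(b_\mu)$ be a finite set of generators of $I_n$. For each $i$ and $\mu$, let $w^{i\mu}$ be an $M$-tuple of variables, and list all these variables as $w=(w_1,\dots,w_L)$. Put
\[
g(w)=\prod_{i=0}^{d+1}h_i^{-1}\,\gamma\Big(s_i^N\sum_\mu b_\mu w^{i\mu}\Big)\,h_i,
\qquad
\fj=\prod_{\sigma\in\Sigma}\fd(g(w)\sigma)\subset P[w].
\]
We claim:
\begin{enumerate}
\item[$(*)$] over the residue field of any prime $\fp$ of $P$, the zero set of $\fj$ is empty or has codimension $\ge2$, and if $\fp$ is maximal it misses a rational point.
\end{enumerate}
If $\fp\supset I_n$, then modulo $\fp$ we have $g(w)=1$ and each $\sigma$ is a face of the standard simplex, so the zero set is empty. Otherwise $s_i^Nb_\mu\notin\fp$ for some $i,\mu$. Fix arbitrary values for the variables other than $w^{i\mu}$. Then $g$ differs from $\gamma$ only by an invertible affine substitution and by left and right translations. So $(*)$ follows from Step 1 and Lemma~\ref{word}.

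If $d=0$, then $(*)$ says that $\fj$ is thin, and (ii) follows by applying Lemma~\ref{thin} to each variable in turn.

\emph{Step 4: proof of {\rm(iii)}.} By $(*)$, the ideal $\fj$ has height $\ge2$. Apply (K5) to the variables $w_L,\dots,w_1,x_1,\dots,x_d$ in this order. Since $\Z$ has dimension one, we find $F\in\fj$ whose lexicographic leading coefficient is $1$. Put $t=x_d$, and make Nagata's change of variables $x_i\mapsto x_i+t^{\nu^{d-i}}$ for $i<d$, with $\nu$ large. Then $P=B[t]$, and the leading coefficient of $F$ with respect to $w_L>\dots>w_1$ is monic in $t$.

Let $\mathcal M$ be a finite set of maximal ideals of $B$. For $\fm\in\mathcal M$ the field $B/\fm$ is finite, and by $(*)$ the image of $\fj$ in $(B/\fm)[t][w]$ is thin. We substitute monic polynomials in $B[t]$ for $w_1,w_2,\dots,w_L$, one after the other. If the degree at each step is large enough, the leading coefficient of $F$ with respect to the remaining variables stays monic in $t$. By Lemma~\ref{thin} and the Chinese remainder theorem, we can at the same time keep the image of $\fj$ thin for each $\fm\in\mathcal M$.

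At the end $g(w)$ has become a short element $g$, and $\fj$ has become the ideal $\fj_0=\prod_\sigma\fd(g\sigma)$ of $B[t]$. This ideal contains a monic polynomial, and $\fj_0+\fm[t]=B[t]$ for all $\fm\in\mathcal M$. So $B[t]/\fj_0$ is a finite $B$-module, and by Nakayama's lemma its annihilator $\fj_0\cap B$ lies in no $\fm\in\mathcal M$. The change of variables did not depend on $\mathcal M$. Hence prime avoidance and the covering principle give (iii).
\end{proof}

\section{Uniform acyclicity of the congruence Stiefel complexes}\label{sec:acyc}

As in \cite{KS}, we need fillings of cycles with controlled norm. We obtain the control by working in an ultrapower. This is possible because the number of elements provided by Proposition~\ref{gp}, and the number of transvections in a short element, do not depend on $n$, $N$ or $\Sigma$.

\subsection{Acyclicity over the ultrapower}
Fix integers $2\le n_1<n_2<\cdots$ and a non-principal ultrafilter on the set of indices $j$. Let $R$ be the ultrapower of $P$, and let $I\subset R$ be the ultraproduct of the ideals $I_{n_j}$. Then $R$ is a domain. Simplices are defined by first-order conditions, so $X^m_r(R,I)$ is the ultraproduct of the complexes $X^m_r(P,I_{n_j})$, and Lemma~\ref{trans} holds for $(R,I)$. For $s\in R$ put
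\[
J(s)=\bigcap_{\nu\ge1}s^\nu I .
\]
Since $R$ is a domain, $sJ(s)=J(s)$.

\begin{thm}\label{acyclic}
For $r\ge2m+2$, the complex $X=X^m_r(R,I)$ is half-acyclic and has half-acyclic links.
\end{thm}

\begin{proof}
We use induction on $m$, and for fixed $m$ induction on $d$. The case $m=0$ is vacuous, so let $m\ge1$. Then $X$ is non-empty.

\emph{Step 1: links.} By transitivity it suffices to consider the link of $e_S$ with $S\ne\emptyset$. Forgetting the coordinates along $e_S$ maps it to $X^{m-|S|}_{r-|S|}(R,I)$. The preimage of a simplex $\sigma$ is the join of $|\sigma|$ copies of the set $I^{\oplus S}$, so it is half-acyclic. By induction and Lemma~\ref{fibre}, the link is half-acyclic.

\emph{Step 2: general position.} Let $z\in\Hr_k(X)$ with $k\ge0$ and $2k+3\le m$. There is a countable subcomplex $K\subset X$ that carries $z$ and has half-acyclic links. To build it, start with a finite subcomplex carrying $z$. For each of its non-empty simplices $\sigma$, use Step 1 to fill a basis of the cycles of its link in the relevant degrees, and adjoin the joins of $\sigma$ with these fillings. Repeat this countably many times.

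Enumerate the simplices of $K$ and represent each by a sequence of simplices. Let $\Sigma_j$ consist of the $j$-th terms of the first $\lfloor n_j/2m\rfloor$ of these sequences. Apply Proposition~\ref{gp} to $\Sigma_j$ with $N=j$, and pass to the ultraproduct. We obtain elements $h_i,s_i$, and either $g$ or $g_i,y_i$, which have the stated properties for all simplices $\sigma$ of $K$.

\emph{Step 3: the short elements fix $z$.} Each of $g$ and $g_i$ is a finite product of elements of the form $h_l^{-1}\tau_u(c)h_l$, where $c\in J(s_l)$ and $u$ is one of the vectors of Lemma~\ref{word}. For such $u$ we have $\lambda\tau_u(c)=\lambda$ or $\lambda'\tau_u(c)=\lambda'$. Apply Lemma~\ref{move}(b) with $h=h_l$, $s=s_l$ and $J=J(s_l)$ to the inclusion of $K$ and its translate by this factor. It shows that each factor fixes $z$. Hence so does the product.

\emph{Step 4: the case $d=0$.} Apply Lemma~\ref{move}(a) with $h=1$, $s=1$ and $J=I$. Take $\varphi=g|_K$, and let $\psi$ send each vertex of color $i$ to $e_i$. The map $\psi$ factors through a simplex, so $z=gz=0$.

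\emph{Step 5: the case $d\ge1$.} At the index $j$ we have a decomposition $P=B_j[t]$. Let $B^*\subset R$ be the ultraproduct of the $B_j$. For $\alpha\in B^*$, the termwise substitution $t\mapsto\alpha t$ is an endomorphism $\varepsilon_\alpha$ of $R$. It fixes $B^*$ and preserves $I$, so it acts on $X$.

Write $y_i=(y_{ij})_j$. By the Artin--Rees lemma there are exponents $\nu_j$ with
\[
y_{ij}^{\nu_j}P\cap I_{n_j}\subset y_{ij}^{\,j}I_{n_j}\qquad(0\le i\le d).
\]
The elements $\eta_i=(y_{ij}^{\nu_j})_j$ generate the unit ideal of $B^*$, and $\eta_iR\cap I\subset J(y_i)$.

Suppose that $\alpha-\beta\in\eta_iB^*$, and put $\varphi=\varepsilon_\alpha\circ g_i|_K$ and $\psi=\varepsilon_\beta\circ g_i|_K$. These maps agree modulo $\eta_i$. They also agree modulo $I$, since they preserve colors. So they agree modulo $J(y_i)$. Moreover $y_i$ lies in $\fd(\varphi\sigma)$ and in $\fd(\psi\sigma)$ for all $\sigma$, because it is fixed by $\varepsilon_\alpha$ and $\varepsilon_\beta$. Step 3 and Lemma~\ref{move}(a) give
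\[
\varepsilon_\alpha z=\varepsilon_\alpha(g_iz)=\varepsilon_\beta(g_iz)=\varepsilon_\beta z .
\]
We can pass from $\alpha=1$ to $\alpha=0$ in $d+1$ such steps, so $z=\varepsilon_0z$. Finally, $\varepsilon_0$ factors through the complex over $B^*$, which is the complex for $d-1$ variables. By induction $z=0$.
\end{proof}

\subsection{From the ultrapower to bounded cochains}

\begin{cor}\label{bounded}
Fix $d$, $\fb$, $r\ge2m+2$ and $k\ge0$ with $2k+3\le m$. For all sufficiently large $n$, the complex $X=X^m_r(P,I_n)$ is connected, and for every Banach space $V$ the complex
\[
0\to V\to\ell^\infty(X_0;V)\to\dots\to\ell^\infty(X_k;V)\to\ell^\infty(X_{k+1};V)
\]
is exact. Here $X_i$ is the set of $i$-simplices, with vertices ordered by color.
\end{cor}

\begin{proof}
We claim that for each $N$ there is $N'$ such that, for all large $n$, every reduced cycle of degree $\le k$ on at most $N$ vertices bounds in a subcomplex with at most $N'$ vertices. Otherwise there are $n_1<n_2<\cdots$ and subcomplexes $K_j\subset X^m_r(P,I_{n_j})$ with at most $N$ vertices, each carrying such a cycle that bounds in no subcomplex with at most $j$ vertices. The ultraproduct $K$ of the $K_j$ is finite. By Theorem~\ref{acyclic}, its reduced homology in degrees $\le k$ dies in a finite subcomplex $K'\supset K$. For almost all $j$, the inclusion $K\subset K'$ has a copy $K_j\subset K_j'$ in $X^m_r(P,I_{n_j})$. This is a contradiction.

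There are only finitely many complexes on $N'$ vertices. So the filling can be chosen with $\ell^1$-norm at most a constant times that of the cycle.

Now define a partial contraction $T$ of the augmented chain complex. Put $T_{-1}(1)=e_1$, and for $\sigma\in X_i$ with $i\le k$ let $T_i\sigma$ be such a filling of the cycle $\sigma-T_{i-1}\partial\sigma$. By induction on $i$, for all large $n$ the chains $T_i\sigma$ have uniformly bounded numbers of vertices and uniformly bounded norms. Thus $X$ is connected, and the adjoint of $T$ contracts the complex of bounded cochains in the stated range.
\end{proof}

\section{Computations in spectral sequences}\label{sec:ss}

\subsection{Proof of Theorem~\ref{poly}}
Fix $d$, $\fb$ and an upper bound for the ranks under consideration. Let $n$ be so large that Corollary~\ref{bounded} holds in all these ranks, and put $I=I_n$. We consider any group
\begin{equation}\label{sandwich}
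E_r(P,I)\subset\Gamma_r\subset G_r(I),\qquad r\ge3 .
\end{equation}
By (K2) and (K3), the group $G_r(P)$ acts trivially on $G_r(I)/E_r(P,I)$, so it normalizes $\Gamma_r$. For $3\le j\le r$, the group $\Gamma_j=\Gamma_r\cap G_j(P)$ satisfies \eqref{sandwich} in rank $j$. The stabilizer of $e_S$ in $\Gamma_r$ is $U_S(I)\rtimes(\Gamma_r\cap L_S)$, and a permutation of the hyperbolic planes conjugates $\Gamma_r\cap L_S$ to $\Gamma_{r-|S|}$.

The next lemma adapts an argument familiar from excision in K-theory; compare \cite{Charney,SuW}.

\begin{lem}\label{invariance}
The restriction $\res\colon\Hb^\bullet(\Gamma_r)\to\Hb^\bullet(\Gamma_{r-1})$ satisfies $\res\circ\, c_g^*=\res$ for all $g\in G_r(P)$, where $c_g$ is conjugation by $g$.
\end{lem}

\begin{proof}
The elements $g$ with this property form a subgroup. For $g\in U_{\{1\}}(P)$, the inclusion of $\Gamma_{r-1}$ and its conjugate by $g$ are both sections of the projection $U_{\{1\}}(I)\rtimes\Gamma_{r-1}\to\Gamma_{r-1}$. By (B1) they induce the same map on $\Hb^\bullet$. The same argument applies to the opposite unipotent group, which fixes $f_1$. These two groups generate $E_r(P)=G_r(P)$.
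\end{proof}

\begin{lem}\label{trans2}
If $m\ge5$ and $r\ge2m+2$, then $\Gamma_r$ is transitive on the simplices of $X^m_r(P,I)$ with a given set $S$ of colors.
\end{lem}

\begin{proof}
For $8\le j\le r$ the complex $X^3_j(P,I)$ is connected. By Lemma~\ref{trans}, the group $G_j(I)$ is therefore generated by the stabilizers of $e_1$, $e_2$ and $e_3$. These are conjugate in $G_j(P)$, so in $G_j(I)/E_j(P,I)$ each has the same image as $G_{j-1}(I)$. Hence $G_j(I)=E_j(P,I)\,G_{j-1}(I)$. Since $r-|S|\ge7$, iterating and conjugating gives $G_r(I)=\Gamma_r\,L_S(I)$. Now apply Lemma~\ref{trans}.
\end{proof}

\begin{prop}\label{quillen}
The map $\res\colon\Hb^q(\Gamma_r)\to\Hb^q(\Gamma_{r-1})$ is injective for $r\ge4q+5$ and surjective for $r\ge4q+8$.
\end{prop}

\begin{proof}
For $q\le1$ the map is always bijective. Let $q\ge2$, and assume the statement in lower degrees. Let $m=2k+3\ge5$ with $r\ge2m+2$, and put $X=X^m_r(P,I)$. As in Quillen's method \cite{DH,MonodStab}, consider the double complex
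\[
\ell^\infty(\Gamma_r^{\,j+1}\times X_{p-1})^{\Gamma_r},\qquad p,j\ge0,
\]
where $X_{-1}$ is a point. For fixed $j$ it is the complex of Corollary~\ref{bounded} with $V=\ell^\infty(\Gamma_r^{\,j})$. So its total cohomology vanishes in degrees $\le k+1$.

By Lemma~\ref{trans2}, (B3) and (B1), the other spectral sequence has
\[
\mathrm E_1^{p,j}=\bigoplus_{S\subset\{1,\dots,m\},\ |S|=p}\Hb^j(\Gamma_{r-p}).
\]
By Lemma~\ref{invariance}, every face map induces the standard restriction. Hence $d_1=\delta\otimes\res$, where $\delta$ is the differential of the augmented cochain complex of a simplex. That complex is exact. So for $p\ge1$ we have $\mathrm E_2^{p,j}=0$ whenever $\Hb^j(\Gamma_{r-p+1})\to\Hb^j(\Gamma_{r-p})$ is surjective and $\Hb^j(\Gamma_{r-p})\to\Hb^j(\Gamma_{r-p-1})$ is injective. By induction,
\begin{equation}\label{E2}
\mathrm E_2^{p,j}=0\qquad\text{if } p\ge1,\ j<q\text{ and } r-p\ge4j+7 .
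\end{equation}

Let $r\ge4q+5$ and take $k=q-1$. Then $\mathrm E_\infty^{0,q}=0$. The higher differentials leaving the position $(0,q)$ land at $(p,q-p+1)$ with $p\ge2$, where \eqref{E2} applies. Hence $d_1$ is injective on $\mathrm E_1^{0,q}$. Since $d_1\alpha=(\res\alpha,\dots,\res\alpha)$, the map $\res$ is injective.

Let $r\ge4q+8$ and take $k=q$. Then $\mathrm E_\infty^{1,q}=0$. No higher differential arrives at the position $(1,q)$. Those leaving it land at $(p,q-p+2)$ with $p\ge3$, where \eqref{E2} applies. Hence $\mathrm E_2^{1,q}=0$. For $\beta\in\Hb^q(\Gamma_{r-1})$, the $d_1$-cocycle $(\beta,\dots,\beta)$ is therefore of the form $d_1\alpha$. Thus $\beta=\res\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{poly}]
Let $r\ge4q+5$. By Lemma~\ref{invariance} and Proposition~\ref{quillen}, the group $G_r(P)$ acts trivially on $\Hb^q(\Gamma_r)$. So (B2) gives
\begin{equation}\label{transfer}
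\Hb^q(\Delta)\xrightarrow{\ \sim\ }\Hb^q(\Gamma_r)\qquad\text{if }\Gamma_r\subset\Delta\subset G_r(P)\text{ and }[\Delta:\Gamma_r]<\infty .
\end{equation}

For (P1), take $\fb=P^+$ and $\Gamma_r=G_r(I)$, which has finite index in $G_r(P^+)$. The map $\Hb^q(G_r(P^+))\to\Hb^q(\Gamma_r)$ is bijective by \eqref{transfer}, and its analogue in rank $r-1$ is injective by (B2). Hence $\Hb^q(G_r(P^+))\to\Hb^q(G_{r-1}(P^+))$ is injective for $r\ge4q+5$ and surjective for $r\ge4q+8$. Replacing $r$ by $r+1$ gives (P1).

For (P2), take $\fb=P$. A finite-index subgroup $\Delta<G_r(P)$ contains a normal subgroup $H$ of $G_r(P)$ of finite index. Let $\fq$ be the set of $b\in P$ such that $x_\alpha(b)\in H$ for all short roots $\alpha$. It is an additive subgroup of finite index, and it is an ideal by the commutator formula in subsystems of type $A_2$. For $b\in\fq$ and $c\in P$, the formula
\[
[x_{\epsilon_i-\epsilon_j}(b),x_{2\epsilon_j}(c)]=x_{\epsilon_i+\epsilon_j}(\pm bc)\,x_{2\epsilon_i}(\pm b^2c)
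\]
shows that $H$ contains the long root elements with parameter $b^2c$. The ideal generated by the squares of the elements of $\fq$ contains a power of $\fq$, so it has finite index. Hence $H\supset E_r(P,I_n)$ for all large $n$. Apply \eqref{transfer} with $\Gamma_r=H\cap G_r(I_n)$ to both $\Delta$ and $G_r(P)$. It follows that $\Hb^q(G_r(P))\to\Hb^q(\Delta)$ is bijective for $r\ge4q+5$. It is injective in all degrees by (B2), which gives (P2).
\end{proof}

\subsection{Simplicial polynomial rings}
Let $A$ be a finitely generated ring. Write $A=P_0/\fk$, where $P_0$ is a polynomial ring over $\Z$ and $\fk=(\rho_1,\dots,\rho_c)$. Let $Q=\Z[\xi_1,\dots,\xi_c]$ act on $P_0$ through $\xi_i\mapsto\rho_i$, and on $\Z$ through $\xi_i\mapsto0$. The two-sided bar construction
\[
P_p=P_0\otimes Q^{\otimes p}\otimes\Z
\]
is a simplicial ring augmented over $A$, and each $P_p$ is a polynomial ring over $\Z$ in finitely many variables. We do not need it to be acyclic. For $r\ge3$ and a subgroup $\Delta\subset E_r(A)$, let $\Delta_p$ be the preimage of $\Delta$ in $G_r(P_p)$. Then $\Delta_\bullet$ is a simplicial group.

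\begin{lem}\label{descent}
The augmentation induces an isomorphism from $\Hb^\bullet(\Delta)$ to the total cohomology of the double complex $\ell^\infty(\Delta_p^{\,j})$, $p,j\ge0$, of inhomogeneous bounded cochains.
\end{lem}

\begin{proof}
Let $\pi=\pi_0(\Delta_\bullet)$. For fixed $j$, the components of the simplicial group $\Delta_\bullet^{\,j}$ are indexed by $\pi^j$. They are all isomorphic to the identity component $K$, which is a connected Kan complex with abelian fundamental group. By (B4), the complex $\ell^\infty(K_\bullet)$ is a resolution of $\R$. By the open mapping theorem, primitives in this complex can be chosen with a linear bound on the norm. Hence $\ell^\infty(\Delta_\bullet^{\,j})=\ell^\infty(\pi^j;\ell^\infty(K_\bullet))$ is a resolution of $\ell^\infty(\pi^j)$. So the total cohomology is $\Hb^\bullet(\pi)$.

The map $\Delta_0\to\Delta$ is onto, with kernel $G_r(\fk)$. We have $\pi=\Delta_0/H$, where
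\[
H=\{g(\rho)\mid g\in G_r(P_0[\xi]),\ g(0)=1\}.
\]
The group $H$ is normal in $G_r(P_0)$ and contains every root element with parameter in $\fk$. So it contains $E_r(P_0,\fk)$. By (K2) and (K3), the kernel $G_r(\fk)/H$ of $\pi\to\Delta$ is abelian, and (B1) applies.
\end{proof}

Passing to mapping cones, we obtain the following statement.

\begin{cor}\label{descent2}
Let $3\le r\le r'$, and let $\Delta\subset E_r(A)$ and $\Delta'\subset E_{r'}(A)$ be subgroups with $\Delta\subset\Delta'$. If $\Delta_p\to\Delta_p'$ is an $\ell$-equivalence for every $p$, then so is $\Delta\to\Delta'$.\qed
\end{cor}

\subsection{Proof of Key Lemma~\ref{key}}
Throughout, $r\ge r_0$.

\subsubsection{Finitely generated non-unital rings}
Let $\fa$ be a finitely generated non-unital ring, let $A=\Z\oplus\fa$ be its unitalization, and put $N_r=E_r(A)\cap G_r(\fa)$. After translating the variables by integers, the kernel of $P_p\to A\to\Z$ is $P_p^+$. By (K2), the preimage of $N_r$ in $G_r(P_p)$ is then $G_r(P_p^+)$. By (P1) and Corollary~\ref{descent2}, the inclusion $N_r\to N_{r+1}$ is an $\ell$-equivalence.

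By (K4), the subgroup $N_r$ is normal in $G=G_r(\fa)$ with nilpotent quotient. So restriction from $G$ to $N_r$ is injective in all degrees. We claim that
\begin{equation}\label{EtoG}
\Hb^j(G_r(\fa))\xrightarrow{\ \sim\ }\Hb^j(N_r)\qquad\text{for } j<\ell .
\end{equation}
Together, these statements imply (i) for $\fa$.

To prove \eqref{EtoG}, take a class in $\Hb^j(N_r)$. As $j<\ell$, it is the restriction of the class of a homogeneous bounded cocycle $c$ on $N_{2r}$. For $g\in G$, the block matrix $\hat g=g^{-1}\oplus g$ is the commutator of $1\oplus g$ with the element of $E_{2r}(A)$ that swaps the two blocks. So $\hat g\in N_{2r}$ by (K3). It acts on $N_r$ by conjugation in the same way as $g$.

Choose a retraction $\theta\colon G\to N_r$ that is equivariant for left multiplication by $N_r$. The cocycle $\alpha=\theta^*c\in\ell^\infty(G^{j+1})^{N_r}$ represents the given class. Its translate $\alpha_g=\alpha(g\,\cdot\,,\dots,g\,\cdot)$ depends only on the coset of $g$. It equals $\theta_g^*c$, where $\theta_g(x)=\hat g^{-1}\theta(gx)$. Both $\theta$ and $\theta_g$ are $N_r$-equivariant maps $G\to N_{2r}$. The prism homotopy between them therefore gives $\alpha_g-\alpha=\delta\beta_g$, where $\beta_g$ is $N_r$-invariant and $\|\beta_g\|\le j\|c\|$. Since this bound is uniform, we can average pointwise over coset representatives $g$, using a right-invariant mean on $G/N_r$. The result is a $G$-invariant cocycle cohomologous to $\alpha$. This proves \eqref{EtoG}.

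\subsubsection{Arbitrary non-unital rings}
Bounded cohomology does not commute with direct limits of groups, so we use the method of acyclic models. The mapping cone in question is
\[
C^j(\fa)=\ell^\infty(\Omega_j(\fa)),\qquad \Omega_j(\fa)=G_{r+1}(\fa)^j\sqcup G_r(\fa)^{j-1},
\]
where the second part is absent for $j=0$. Each part of $\Omega_j$ is represented by a finitely generated non-unital ring $\mathfrak o$, with a universal element $\sigma_0\in\Omega_j(\mathfrak o)$. So every $\sigma$ in that part of $\Omega_j(\fa)$ is the image of $\sigma_0$ under a unique homomorphism $\hat\sigma\colon\mathfrak o\to\fa$. We already know that $C^\bullet(\mathfrak o)$ is exact in degrees $\le\ell$.

For $j\le\ell$ we construct bounded operators $T^j\colon C^j(\fa)\to C^{j-1}(\fa)$, natural in $\fa$, with $\delta T^j\delta=\delta$. Start with $T^0=0$. Given $T^j$, the natural operator $\Pi=1-\delta T^j$ kills coboundaries, so it kills all cocycles in $C^j(\mathfrak o)$. For any $\fa$ and any cocycle $c\in C^j(\fa)$ we get
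\[
(\Pi c)(\sigma)=(\Pi\hat\sigma^*c)(\sigma_0)=0 .
\]
Thus $c=\delta T^jc$, and $C^\bullet(\fa)$ is exact in degree $j$.

If $j<\ell$, then $\delta C^j(\mathfrak o)$ is the space of cocycles in $C^{j+1}(\mathfrak o)$, so it is closed. By the open mapping and Hahn--Banach theorems, there is a bounded functional $\mu$ on $C^{j+1}(\mathfrak o)$ with $\mu(\delta c)=(\Pi c)(\sigma_0)$ for all $c\in C^j(\mathfrak o)$. On each part of $\Omega_j(\fa)$ define $(T^{j+1}c)(\sigma)=\mu(\hat\sigma^*c)$. This operator is natural and bounded. It satisfies $T^{j+1}\delta=\Pi$, whence $\delta T^{j+1}\delta=\delta$. This completes the induction and proves (i).

\subsubsection{Subgroups of finite index}
Let $A$ be a finitely generated ring, let $\Gamma<G_r(A)$ have finite index, and put $\Delta=\Gamma\cap E_r(A)$. Each $\Delta_p$ has finite index in $G_r(P_p)$. By (P2) and Corollary~\ref{descent2}, the inclusion $\Delta\to E_r(A)$ is an $\ell$-equivalence.

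Now apply \eqref{EtoG} to $\fa=A$. Its unitalization is $\Z\times A$, so $N_r=E_r(A)$. It follows that for $j<\ell$ the composition
\[
\Hb^j(G_r(A))\to\Hb^j(\Gamma)\to\Hb^j(\Delta)
\]
is bijective. By (B2) and (K4), both maps are injective in every degree. So the first is bijective for $j<\ell$, which proves (ii).\qed

\appendix

\section{Tools from bounded cohomology and K-theory}\label{app:facts}

For the first three facts see \cite{MonodBook}. The fourth is a case of Gromov's mapping theorem \cite{Gromov}, in the simplicial form of \cite[Thm.~D]{Ivanov}.
\begin{enumerate}
\item[(B1)] An epimorphism with amenable kernel induces an isomorphism on $\Hb^\bullet$. For every group, $\Hb^0=\R$ and $\Hb^1=0$.
\item[(B2)] The restriction $\Hb^\bullet(G)\to\Hb^\bullet(H)$ is injective if $H$ has finite index, or if $H$ is normal with amenable quotient. If $H$ is normal of finite index, the image is $\Hb^\bullet(H)^G$.
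\item[(B3)] There is a natural isomorphism $\Hb^\bullet(G;\ell^\infty(G/H))\cong\Hb^\bullet(H)$.
\item[(B4)] If $K$ is a connected Kan complex with amenable fundamental group, then the complex $0\to\R\to\ell^\infty(K_0)\to\ell^\infty(K_1)\to\cdots$ is exact.
\end{enumerate}
In the following facts, $r\ge3$.
\begin{enumerate}
\item[(K1)] Finitely generated projective $P$-modules are free (Quillen, Suslin; see \cite{Lam}).
\item[(K2)] $G_r(P)=E_r(P)$ \cite{GMV}.
\item[(K3)] For every ring $R$ and ideal $\fa$, the group $E_r(R,\fa)$ is normal in $G_r(R)$ and contains $[E_r(R),G_r(\fa)]$ \cite{Vaserstein}. In particular, $E_r(R)$ is normal.
\item[(K4)] If $R$ is a finitely generated ring, then $G_r(R)/E_r(R)$ is nilpotent \cite{HV}.
\item[(K5)] Let $R$ be Noetherian and $\fj\subset R[w]$ an ideal. The ideal of leading coefficients of elements of $\fj$ has height at least that of $\fj$, where the unit ideal has infinite height (Suslin; see \cite[Ch.~III, \S3]{Lam}).
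\end{enumerate}

\section{Colored complexes}\label{app:col}

A simplicial complex is \emph{$m$-colored} if its vertices are labelled by a set of $m$ colors so that the vertices of each simplex have distinct colors. We call it \emph{half-acyclic} if $\Hr_k=0$ whenever $2k+3\le m$. For $m\ge1$ this includes being non-empty. The link of a simplex $\sigma$ is regarded as $(m-|\sigma|)$-colored. A complex has \emph{half-acyclic links} if the links of all its non-empty simplices are half-acyclic.

The join of two half-acyclic complexes, with $m$ and $m'$ colors, is half-acyclic with $m+m'$ colors. Indeed, its homology lives in degrees $i+j+1$ with $2i\ge m-2$ and $2j\ge m'-2$.

The first lemma is a form of Quillen's fiber lemma \cite{Quillen}. For a color-preserving simplicial map $\pi$, we regard the preimage $\pi^{-1}(\sigma)$ of a closed simplex as $|\sigma|$-colored.

\begin{lem}\label{fibre}
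Let $\pi\colon Y\to K$ be a color-preserving simplicial map of $m$-colored complexes. Suppose that $K$ has half-acyclic links and that all $\pi^{-1}(\sigma)$ are half-acyclic. Then $\pi$ induces an isomorphism on $\Hr_k$ for $2k+3\le m$.
\end{lem}

\begin{proof}
Order the disjoint union of the face posets of $Y$ and $K$ by adding the relations $\rho<\sigma$ whenever $\pi(\rho)\subset\sigma$. Via $\pi$, this poset deformation retracts onto the face poset of $K$. Build it from the face poset of $Y$ by adding the simplices $\sigma$ of $K$ in order of decreasing dimension. Each step attaches a cone over $\pi^{-1}(\sigma)*\Lk(\sigma)$, which is half-acyclic with $m$ colors. So the relative homology vanishes in degrees $\le k+1$.
\end{proof}

Call an $m$-colored flag complex \emph{ample} if, for every color $i$, every set of vertices whose colors are distinct and different from $i$ has a common neighbor of color $i$. The set may be empty, and it need not be a simplex. The second lemma is a colored variant of the common-neighbor criterion for clique complexes \cite{Meshulam}.

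\begin{lem}\label{ample}
Ample complexes are half-acyclic.
\end{lem}

\begin{proof}
Let $Y$ be ample. Let $W$ be a set of vertices with distinct colors, and let $C$ be a set of colors not used by $W$. For each $i\in C$ choose a subset $W_i\subset W$, and keep the vertices of color $i$ that are adjacent to all of $W_i$. The full subcomplex on the vertices kept is ample with colors $C$: to find a common neighbor of a given set, add $W$ to it.

We use induction on $m$. For $m\le2$ the claim is at most that $Y$ is non-empty, so let $m\ge3$. Choose a vertex $u$ of color $1$ and start with its star, which is contractible. For $i=2,\dots,m$ in turn, add the missing vertices $v$ of color $i$. Such a vertex is attached along the full subcomplex on two kinds of vertices: the neighbors of $v$ with colors $2,\dots,i-1$, and the common neighbors of $u$ and $v$ with colors $>i$. This subcomplex is ample with $m-2$ colors. Finally, add the remaining vertices of color $1$. Their links are ample with $m-1$ colors.

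If $2k+3\le m$, then by induction all the attaching complexes have $\Hr_{k-1}=0$. Hence $\Hr_k(Y)=0$.
\end{proof}

\end{document}
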